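\documentclass[11pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\free}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fc}{\mathcal{F}}
\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{\textbf{\Large Subgroups of hyperbolic extensions of free groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to finite index, the finitely presented subgroups of the hyperbolic groups $F_n\rtimes F_k$. They are exactly the hyperbolic groups that are virtually free-by-free, with kernel of any rank, and each of them virtually occurs as a quasiconvex subgroup. We also solve this problem for the extensions of Dowdall and Taylor, whose monodromy quasi-isometrically embeds in the free factor complex, when that monodromy is free. Their quasiconvex subgroups of infinite index are virtually the hyperbolic graphs of free groups with quasiconvex edge groups, and all such groups occur. In particular, every hyperbolic $\mathcal{VH}$ square complex group occurs. The extensions are built by Dehn filling, and progress in the factor complex is detected by counting syllables.
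\end{abstract}

\section{Introduction}

Write $\free$ for a free group of finite rank at least $3$. The preimage in $\Aut(\free)$ of a subgroup $\Gamma\le\Out(\free)$ is an extension
\[1\longrightarrow\free\longrightarrow E_\Gamma\longrightarrow\Gamma\longrightarrow1 .\]
Dowdall and Taylor \cite{DT1} proved that $E_\Gamma$ is hyperbolic when $\Gamma$ is purely atoroidal and convex cocompact. Their theorem supplies many hyperbolic groups, and it raises the problem of what these groups contain:

\medskip
\emph{Which groups occur as subgroups of a hyperbolic extension $E_\Gamma$?}
\medskip

We answer this for finitely presented subgroups, up to finite index, when $\Gamma$ is free. In that case $E_\Gamma\cong\free\rtimes\Gamma$.

\subsection{Statements of results}

A subgroup $\Gamma\le\Out(\free)$ is \define{purely atoroidal} if none of its infinite-order elements fixes a nontrivial conjugacy class. It is \define{convex cocompact} if it is finitely generated and its orbit map to the free factor complex $\fc$ is a quasi-isometric embedding. A group is \define{free-by-free} if it has a free normal subgroup, of any rank, with free quotient. A group \define{virtually embeds} in $E$ if one of its finite-index subgroups embeds in $E$. In the statements below, $\free$ and $\Gamma$ depend on $G$.

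\begin{theorem}\label{th:all}
For a finitely presented group $G$, the following are equivalent.
\begin{enumerate}
\item[(1)] $G$ is hyperbolic and virtually free-by-free.
\item[(2)] $G$ virtually embeds in a hyperbolic group $E_\Gamma$ with $\Gamma$ free of finite rank.
\item[(3)] $G$ virtually embeds as a quasiconvex subgroup of such a group.
\end{enumerate}
\end{theorem}

So for the property of being a subgroup, it makes no difference whether the kernel is finitely generated. The convex cocompact extensions have their own characterization.

\begin{theorem}\label{th:cc}
For a finitely presented group $G$, the following are equivalent.
\begin{enumerate}
\item[(1)] $G$ is hyperbolic and virtually splits as a finite graph of finitely generated free groups with quasiconvex edge groups.
\item[(2)] $G$ virtually embeds in a group $E_\Gamma$ with $\Gamma$ free, purely atoroidal and convex cocompact, and the image contains no finite-index subgroup of $\free$.
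\item[(3)] $G$ virtually embeds as a quasiconvex subgroup of infinite index in such a group.
\end{enumerate}
\end{theorem}

The groups in Theorem~\ref{th:cc}(1) are virtually special by Wise's theorem \cite{Wis21}. They include many groups whose definitions have nothing to do with automorphisms of free groups.

\begin{corollary}\label{cor:VH}
Let $G$ be a hyperbolic group that is the fundamental group of a compact nonpositively curved $\mathcal{VH}$ square complex. Then $G$ virtually embeds as a quasiconvex subgroup of $E_\Gamma$ for some free, purely atoroidal, convex cocompact $\Gamma$. The same holds for every graph product of finite groups over a finite bipartite graph without $4$--cycles.
\end{corollary}

This covers, for example, the standard lattices of Bourdon's right-angled Fuchsian buildings whose chambers have an even number of sides.

Both theorems rest on an embedding theorem that needs no passage to finite index. A graph of free groups is \define{clean} if each edge group is a free factor of the adjacent vertex groups. It is \define{acylindrical} if there is a bound on the length of a segment of its Bass--Serre tree fixed by a nontrivial element.

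\begin{theorem}\label{th:embed}
Let $G$ be a hyperbolic group that splits as a finite clean graph of finitely generated free groups. Then $G$ is a quasiconvex subgroup of infinite index in a hyperbolic group $E_\Gamma$, where $\Gamma$ is free of finite rank and purely atoroidal. If the splitting is acylindrical, then $\Gamma$ can be chosen convex cocompact.
\end{theorem}

\begin{remark}
These results concern free monodromy only. They do not determine which groups $\Gamma$ have hyperbolic extensions, and they do not decide whether all the groups $E_\Gamma$ are linear or CAT(0).
\end{remark}

\subsection{Motivation and some previous results}

The model for Theorem~\ref{th:all} is the case of a cyclic quotient. Feighn and Handel \cite{FH} described the finitely generated subgroups of mapping tori of free group automorphisms. Chong and Wise \cite{CW} embedded partial HNN extensions of free groups in ascending ones. The closest earlier result is due to Linton \cite{Lin}: every hyperbolic free-by-cyclic group is a quasiconvex subgroup of a hyperbolic group $F_n\rtimes\Z$. By a theorem of Kielak and Linton \cite{KL}, this applies virtually to the two-dimensional hyperbolic special groups with vanishing second $L^2$--Betti number. A subgroup of $F_n\rtimes \Z$ cannot have positive Euler characteristic, so the groups of positive Euler characteristic require a nonabelian quotient. One must then control all products of several partial automorphisms at once.

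The implications (2)$\Rightarrow$(1) in both theorems follow quickly from known results. One is Gersten's theorem on subgroups of two-dimensional hyperbolic groups \cite{Ger}. The other is the quasiconvexity of infinite-index finitely generated subgroups of the fiber, due to Dowdall--Taylor \cite{DT2} and Mj--Rafi \cite{MR}. The new content is that these necessary conditions are sufficient.

Clean graphs of free groups, and the idea of extending their edge maps to automorphisms, go back to Wise \cite{Wis02}. Jankiewicz and Schreve \cite{JS} study their profinite properties and show that they are free-by-free. Constructions of free convex cocompact groups usually take high powers of fully irreducible elements, as in \cite{BFH} and \cite[Section 9]{DT1}. That method is not available here. Our generators are prescribed on free factors, so they may move a base point of $\fc$ only a bounded distance, and progress appears only along longer words. The argument we use instead is in the spirit of the ordering arguments for subsurface projections, as in Mangahas--Taylor \cite{MT}.

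\subsection{Outline of proof}

Let $G$ be a clean graph of free groups with vertex groups $A_v$ and edge groups $B_e$. We enlarge each $A_v$ to a free group $F_v$ of one common rank, which replaces $G$ by a free product $G^*$ of $G$ with a free group. In Section~\ref{sec:comp} we choose complements $F_v=B_e*D_e$ in general position.

To turn $G^*$ into an extension it remains to identify, across each edge, the complements $D_e$ and $D_{\bar e}$. In Section~\ref{sec:fill} we show that the subgroups $D_e*D_{\bar e}$ form a malnormal quasiconvex family in $G^*$. The identifications are therefore a Dehn filling of $G^*$. For a long filling the quotient is hyperbolic and $G$ survives as a quasiconvex subgroup. No flaring estimate is needed.

In Section~\ref{sec:cc} we prove convex cocompactness. Crossing an edge makes a short $D_e$--syllable long, and a long syllable produces at least two short syllables for every following edge. Acylindricity forces this process to start along every long path. Whitehead's lemma prevents it from arriving at a vertex from two opposite directions for elements of a single free factor. These facts give a linear lower bound on distance in $\fc$. Section~\ref{sec:apps} deduces Theorems~\ref{th:all} and~\ref{th:cc}.

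\section{Preliminaries}

Two subgroups $H,K$ of a group are \define{transverse} if $H\cap gKg\inv=1$ for every $g$. A family $\{W_i\}$ is \define{malnormal} if $W_i\cap gW_jg\inv\ne1$ implies that $i=j$ and $g\in W_i$.

\subsection{Free groups}

We use the following classical facts about a free group $F$. Free factors are malnormal. If $B$ is a free factor of $F$ and $K\le F$, then $K\cap B$ is a free factor of $K$ (Kurosh). A finitely generated subgroup is separable and is a free factor of a finite-index subgroup (M.~Hall). The intersection of two finitely generated subgroups is finitely generated (Howson).

\begin{lemma}\label{lem:forest}
Let $X$ be a basis of $F$, let $X_0\subset X$, and let $K\le F$ be finitely generated and transverse to $\langle X_0\rangle$. Then there is a bound on the length of a subword in the letters $X_0^{\pm1}$ of the reduced word, or of the reduced cyclic word, of an element of $K$.
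\end{lemma}

\begin{proof}
Such a subword labels an immersed path in the Stallings graph of $K$. By transversality, the edges of this finite graph with labels in $X_0$ form a forest.
\end{proof}

We need Cooper's bounded cancellation lemma \cite{Coo} in the following form.

\begin{lemma}\label{lem:bcc}
For any two finite bases $X,X'$ of $F$ there is $c\ge0$ with this property. Let $u_1,\dots,u_m$ be disjoint subwords of the reduced cyclic $X$--word of a conjugacy class $\alpha$. Rewrite each $u_i$ as a reduced $X'$--word, and suppose that it has more than $4c$ letters. After deleting $2c$ letters from each end, these words occur disjointly in the reduced cyclic $X'$--word of $\alpha$.
\end{lemma}

The \define{Whitehead graph} of a set of reduced cyclic words in a basis $X$ has vertex set $X^{\pm1}$. It has an edge from $x\inv$ to $y$ for each two-letter subword $xy$.

\begin{lemma}[Whitehead; see \cite{Sta}]\label{lem:whitehead}
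If finitely many nontrivial conjugacy classes all have representatives in one proper free factor of $F$, then their Whitehead graph in any basis is disconnected or has a cut vertex.
\end{lemma}

Suppose that $F=B*D$. A conjugacy class that meets neither factor is represented by a product $b_1d_1\cdots b_md_m$ with $b_i\in B\setminus1$ and $d_i\in D\setminus1$. This product is unique up to cyclic permutation, and the $d_i$ are the \define{$D$--syllables} of the class. A class that meets $B$ or $D$ has no syllables.

Each $D$ will come with a basis, and $|d|$ denotes word length in that basis. We call $d\in D$ \define{full} if every basis element, or its inverse, occurs in the reduced word for $d$ at a position other than the first and the last.

\subsection{Graphs of free groups}

A graph of free groups consists of a finite connected graph $\Lambda$ and the following data. Each vertex $v$ has a finitely generated free group $A_v$. Each oriented edge $e$, with origin $o(e)$ and reverse $\bar e$, has a finitely generated subgroup $B_e\le A_{o(e)}$ and an isomorphism $\phi_e\colon B_e\to B_{\bar e}$, with $\phi_{\bar e}=\phi_e\inv$. The fundamental group is generated by the $A_v$ and by letters $t_e=t_{\bar e}\inv$. The relations are $t_e\inv bt_e=\phi_e(b)$ for $b\in B_e$, and $t_e=1$ on a fixed maximal tree.

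An acylindrical splitting satisfies the following condition for some $\kappa\ge2$.
\begin{itemize}
\item[$(A_\kappa)$] There is no reduced edge path $e_1\cdots e_\kappa$ in $\Lambda$ with nontrivial elements $b_j\in B_{e_j}$ such that $\phi_{e_j}(b_j)$ is conjugate to $b_{j+1}$ in $A_{o(e_{j+1})}$ for all $j<\kappa$.
\end{itemize}
Indeed, such a path would lift to a segment of the Bass--Serre tree fixed by a conjugate of $b_1$.

Call a clean graph of free groups \define{prepared} if $\pi_1\Lambda$ is nonabelian, every $B_e$ has rank at least $2$, and the vertices are divided into \define{main vertices} and \define{midpoints} as follows. Every edge joins a main vertex to a midpoint. A midpoint has valence two, and its group equals both incident edge groups.

\begin{lemma}\label{lem:prepare}
If $G$ splits as a clean graph of free groups, then the free product of $G$ with some nontrivial finitely generated free group has a prepared splitting. If the first splitting satisfies $(A_\kappa)$, then the second satisfies $(A_{2\kappa+1})$.
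\end{lemma}

\begin{proof}
First attach two loops with trivial edge groups. This adds a free factor of rank $2$ to $G$ and preserves $(A_\kappa)$.

Next take a free group $M_e$ of rank $2$ for each oriented edge. Replace $A_v$ by its free product with all the $M_e$ for which $o(e)=v$. Replace $B_e$ by $B_e*M_e$, and extend $\phi_e$ by an isomorphism $M_e\to M_{\bar e}$. This again adds a free factor to $G$. If $e\ne f$ have the same origin, then a conjugacy class meeting both $B_e*M_e$ and $B_f*M_f$ has no letters from $M_e$ or $M_f$ in its reduced cyclic word. Any violation of $(A_\kappa)$ can therefore be conjugated into the original groups. So $(A_\kappa)$ is preserved.

Finally, subdivide each edge once. A reduced path of length $2\kappa+1$ in the subdivided graph contains $\kappa$ consecutive edges of the old graph.
\end{proof}

\subsection{Dehn filling}

\begin{theorem}[Osin \cite{Osi}, Groves--Manning \cite{GM}, Agol--Groves--Manning \cite{AGM}]\label{th:dehn}
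Let $G^*$ be a torsion-free hyperbolic group and let $\{W_i\}$ be a finite malnormal family of quasiconvex subgroups. Let $G\le G^*$ be quasiconvex and transverse to each $W_i$. There are finite sets $\Omega_i\subset W_i\setminus1$ with the following property. Suppose that $N_i\lhd W_i$ is disjoint from $\Omega_i$ and that $W_i/N_i$ is free, for each $i$. Then $E=G^*/\langle\!\langle\bigcup_iN_i\rangle\!\rangle$ is hyperbolic, and $G\to E$ is injective with quasiconvex image.
\end{theorem}

Here is how this follows from the cited statements. The group $G^*$ is hyperbolic relative to $\{W_i\}$ by \cite[Theorem 7.11]{Bow12}. By \cite{Osi,GM}, every sufficiently long filling is hyperbolic relative to the finitely generated free groups $W_i/N_i$, and so is hyperbolic. By transversality, every filling is a $G$--filling in the sense of \cite{AGM}, and the induced filling of $G$ is $G$ itself. By \cite[Propositions 4.3 and 4.4]{AGM}, $G$ embeds in every sufficiently long filling with relatively quasiconvex image. Finitely generated subgroups of the free peripheral groups are undistorted, so the image is undistorted by \cite[Theorem 1.4]{Hru}.

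\section{Complements in general position}\label{sec:comp}

For Sections~\ref{sec:comp}--\ref{sec:cc}, fix a prepared splitting of a hyperbolic group $G$. Choose $n$ that exceeds the rank of every $A_v$ by at least $2$. For each vertex let
\[F_v=A_v*Z_v\]
be free of rank $n$. We will choose complements to the edge groups in $F_v$, and then isomorphisms between those complements.

\subsection{Choosing the complements}

All our complements have the same form. Suppose that $F=B*\langle Y\rangle$, where $Y$ is part of a basis. Let $b$ belong to a fixed basis of $B$, let $w\in B$, and choose distinct integers $n_y$ for $y\in Y^{\pm1}$. Set
\begin{equation}\label{eq:D}
c_y=b^{n_y}w,\qquad d_y=c_y\,y\,(c_{y\inv})\inv,\qquad D=\langle d_y:y\in Y\rangle .
\end{equation}
Then $d_{y\inv}=d_y\inv$ and $F=B*D$, and we give $D$ the basis $\{d_y:y\in Y\}$. A cyclically reduced word $d_{y_1}\cdots d_{y_l}$ is conjugate to
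\begin{equation}\label{eq:cyclic}
y_1\,(w\inv b^{m_1}w)\,y_2\,(w\inv b^{m_2}w)\cdots y_l\,(w\inv b^{m_l}w).
\end{equation}
Here $m_j=n_{y_{j+1}}-n_{y_j\inv}$, with indices modulo $l$. Each $m_j$ is nonzero because $y_{j+1}\ne y_j\inv$.

\begin{lemma}[Main vertices]\label{lem:main}
At a main vertex $v$ there are decompositions $F_v=B_e*D_e$, one for each $e$ with $o(e)=v$, such that the $D_e$ are pairwise transverse and each is transverse to $A_v$.
\end{lemma}

\begin{proof}
We choose the complements one at a time. Let $B=B_e$, let $X$ be a basis of a complement of $B$ in $A_v$, and let $z$ belong to a basis $\mathcal Z$ of $Z_v$. Put
\[Y=\{xz:x\in X\}\cup\mathcal Z,\]
so that $F_v=B*\langle Y\rangle$.

The complements already chosen are transverse to $A_v$, hence to $B$. Apply Lemma~\ref{lem:forest} in the basis made of $Y$ and the basis of $B$. It gives $K$ such that the reduced cyclic words of elements of those complements contain no subword $b^m$ with $|m|>K$. Define $D_e$ by \eqref{eq:D} with $w=1$ and with the $n_y$ differing pairwise by more than $K$. By \eqref{eq:cyclic}, every nontrivial conjugacy class in $D_e$ contains such a subword. So $D_e$ is transverse to the earlier complements.

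Each element of $Y^{\pm1}$ contains exactly one letter of $\mathcal Z^{\pm1}$. In \eqref{eq:cyclic}, cyclically consecutive $\mathcal Z$--letters are separated by an element $x\inv b^{m_j}x'$ of $A_v$, with $x,x'\in X\cup\{1\}$. This element is nontrivial. Thus no $\mathcal Z$--letter cancels, and \eqref{eq:cyclic} is not conjugate into $A_v$.
\end{proof}

\begin{lemma}[Midpoints]\label{lem:mid}
Let $u$ be a midpoint and write $B=A_u$. There are transverse subgroups $D,D'$, with bases, such that $F_u=B*D=B*D'$ and the following holds. If a conjugacy class $\alpha$ has a full $D$--syllable and a conjugacy class $\beta$ has a full $D'$--syllable, then no proper free factor of $F_u$ meets both $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
Let $Y$ be a basis of $Z_u$, and let $\mathcal B\ni b$ be a basis of $B$. Since $|\mathcal B|\ge2$, there is a reduced word $w$ in $\mathcal B$ that does not begin with $b^{\pm1}$ and that contains every reduced two-letter word. Let $p$ be its last letter. Choose a letter $p'\ne p^{\pm1}$ and put $w'=wp'$. Define $D$ and $D'$ by \eqref{eq:D}, using $w$ and $w'$ respectively.

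The cyclic word \eqref{eq:cyclic} is reduced in the basis $\mathcal B\cup Y$. Each of its $Y$--letters is preceded by $p$ in the case of $D$, and by $p'$ in the case of $D'$. Hence $D$ and $D'$ are transverse.

Now write $\alpha$ as an alternating product in $B*D$ and substitute \eqref{eq:D}. Let $y$ be the last $Y$--letter of one syllable and $y'$ the first $Y$--letter of the next. Between them stands $(c_{y\inv})\inv b'c_{y'}$ for some $b'\in B\setminus1$. This is nontrivial when $y'=y\inv$, so no $Y$--letter cancels. Hence the part of each syllable between its first and last $Y$--letters survives in the reduced cyclic word of $\alpha$.

Since $\alpha$ has a full syllable, that cyclic word contains $w$. For every $y\in Y$ it also contains $pyp\inv$ or $py\inv p\inv$. So the Whitehead graph of $\alpha$ contains the complete graph on $\mathcal B^{\pm1}$ and joins every vertex of $Y^{\pm1}$ to $p\inv$. In the same way, the Whitehead graph of $\beta$ joins every vertex of $Y^{\pm1}$ to $(p')\inv$. The union of the two graphs is connected and has no cut vertex. Lemma~\ref{lem:whitehead} completes the proof.
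\end{proof}

At a midpoint, assign $D$ and $D'$ to the two outgoing edges. They are transverse to $A_u=B$, being complements of it. Every oriented edge now has a decomposition
\[F_{o(e)}=B_e*D_e,\]
and $D_e$ has a chosen basis. At each vertex $v$ the groups $D_e$ are pairwise transverse and transverse to $A_v$. The groups $D_e$ and $D_{\bar e}$ have the same rank, which is at least $2$. We abbreviate ``$D_e$--syllable'' to \define{$e$--syllable}.

\subsection{Short and long syllables}

\begin{lemma}\label{lem:longshort}
There is $R\ge1$ such that the following hold for all distinct edges $e,f$ with a common origin $v$ and all nontrivial conjugacy classes $\alpha$ of $F_v$.
\begin{enumerate}
\item[(a)] If $\alpha$ meets $D_e$, then $\alpha$ has an $f$--syllable of length at most $R$.
\item[(b)] If $\alpha$ has $m$ $e$--syllables of length greater than $R$, then it has at least $2m$ $f$--syllables of length at most $R$.
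\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_e$ be the union of a basis of $B_e$ and the chosen basis of $D_e$, and define $X_f$ likewise. A \define{block} of an $X_f$--word is a maximal subword whose letters all lie in $B_f$ or all lie in $D_f$. The group $D_e$ is transverse to both $B_f$ and $D_f$. By Lemma~\ref{lem:forest} there is $K$ such that all blocks in reduced words, and in reduced cyclic words, of elements of $D_e$ have length at most $K$.

A nontrivial class meeting $D_e$ meets neither $B_f$ nor $D_f$. So it has $f$--syllables, and (a) holds whenever $R\ge K$.

Let $c$ be given by Lemma~\ref{lem:bcc} for $X_e$ and $X_f$. Take $R\ge K$ so large that each $d\in D_e$ with $|d|>R$ has $X_f$--length greater than $4c+5K$. Under the hypothesis of (b), the reduced cyclic $X_f$--word of $\alpha$ then has $m$ disjoint subwords of length greater than $5K$ whose blocks have length at most $K$. Each of these subwords has at least six blocks. At least four of them are neither first nor last, and so are blocks of the whole cyclic word. Blocks alternate in type, so at least two of these are $f$--syllables of $\alpha$. This proves (b) for the pair $e,f$. Increasing $R$ preserves both statements, and there are finitely many pairs.
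\end{proof}

Fix this $R$. An element $d\in D_e\setminus1$ is \define{short} if $|d|\le R$ and \define{long} otherwise.

\subsection{Choosing the isomorphisms}

\begin{lemma}\label{lem:iso}
Let $e$ be an edge and let $\Omega$ be a finite subset of $(D_e*D_{\bar e})\setminus1$. There is an isomorphism $\psi\colon D_e\to D_{\bar e}$ such that
\begin{enumerate}
\item[(i)] the map $\psi*\mathrm{id}\colon D_e*D_{\bar e}\to D_{\bar e}$ kills no element of $\Omega$, and
\item[(ii)] both $\psi$ and $\psi\inv$ take short elements to elements that are long and full.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the chosen bases to identify both groups with the free group on $x_1,\dots,x_r$, where $r\ge2$. Replace the elements of $\Omega$ by cyclically reduced conjugates in the free product. Let $u=x_1^qx_2\cdots x_r$, where $q$ exceeds $R$ and the length of every syllable of every element of $\Omega$. Then $u$ is cyclically reduced and is not a proper power. So it commutes with no nontrivial element of length less than $q$.

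Put $\psi(d)=u^Ndu^{-N}$. An element of $\Omega$ lying in one factor is not killed. Any other element of $\Omega$ is conjugate to an alternating product $d_1d_1'\cdots d_md_m'$, which maps to
\[u^Nd_1u^{-N}d_1'\cdots u^Nd_mu^{-N}d_m' .\]
No $d_i$ or $d'_i$ commutes with $u$. By Baumslag's lemma \cite{Bau}, this element is nontrivial for all large $N$.

If $d$ is short, then $d$ does not commute with $u$, so the cancellation in $u^{\pm N}du^{\mp N}$ is bounded independently of $N$. For large $N$ the reduced word is therefore long and begins with $u^{\pm3}$. In particular it is full. There are finitely many short elements, so one $N$ works for all of them.
\end{proof}

\section{Long filling implies hyperbolicity}\label{sec:fill}

Let $G^*$ be the fundamental group of the graph of groups over $\Lambda$ with vertex groups $F_v$ and with the original edge groups and edge maps. Then
\[G^*=G*\Big(\mathop{\ast}_vZ_v\Big).\]
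So $G^*$ is torsion-free and hyperbolic, and $G$ is quasiconvex in it. For each edge $e$, oriented from a main vertex to a midpoint, define
\[W_e=\langle D_e,\ t_eD_{\bar e}t_e\inv\rangle\le G^* .\]

\begin{lemma}\label{lem:W}
The group $W_e$ is the free product of $D_e$ and $t_eD_{\bar e}t_e\inv$. It is transverse to $G$ and quasiconvex in $G^*$.
\end{lemma}

\begin{proof}
Let $e$ run from $v$ to $u$. Since $D_e$ is transverse to $A_v$, each nontrivial $d\in D_e$ has a $Z_v$--term in its normal form for $A_v*Z_v$, even after cyclic reduction. The same holds for $D_{\bar e}$ in $A_u*Z_u$. Thus no nontrivial element of either factor is conjugate into $G$.

Consider a cyclically alternating product of nontrivial elements of $D_e$ and $t_eD_{\bar e}t_e\inv$. The last $Z$--term of one factor and the first $Z$--term of the next lie in the different groups $Z_v$ and $Z_u$. So no $Z$--terms cancel in $G^*$, and the product is not conjugate into $G$. This proves the first two assertions.

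Write $G^*$ as a graph of groups with the single vertex group $G$ and trivial edge groups. By transversality, the finitely generated group $W_e$ acts freely on the Bass--Serre tree. Its orbit map is therefore a quasi-isometric embedding. The orbit map of $G^*$ is Lipschitz, so $W_e$ is undistorted.
\end{proof}

\begin{lemma}\label{lem:malnormal}
The family $\{W_e\}$ is malnormal in $G^*$.
\end{lemma}

\begin{proof}
Let $S$ be the Bass--Serre tree of the splitting of $G^*$ over $\Lambda$. Write $x_v$ for the vertex with stabilizer $F_v$. For $e$ running from $v$ to $u$, let $\eps_e$ be the edge from $x_v$ to $t_ex_u$. Its stabilizer is $B_e=t_eB_{\bar e}t_e\inv$. Both free factors of $W_e$ meet this stabilizer trivially. Hence the Bass--Serre tree of the free product $W_e$ maps to $S$ by a locally injective map, which is an embedding. Its image is $S_e=W_e\eps_e$.

Suppose that $1\ne h\in W_e\cap gW_fg\inv$. Then $h$ preserves $S_e$ and $gS_f$. We must show that $e=f$ and $g\in W_e$. We may multiply $g$ on the left by $W_e$, conjugating $h$ accordingly, and on the right by $W_f$.

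Assume first that $h$ is elliptic. It fixes a vertex of $S_e$ and a vertex of $gS_f$. Edge stabilizers are conjugate into $G$, so by Lemma~\ref{lem:W} it fixes no edge. The two vertices therefore coincide.

If this vertex lies over a main vertex $v$, we may arrange that it is $x_v=gx_v$. Then $g\in F_v$ and $h\in D_e\cap gD_fg\inv$. Transversality gives $e=f$, and malnormality of free factors gives $g\in D_e$. If the vertex lies over a midpoint $u$, we may arrange that it is $t_ex_u=gt_fx_u$. The same argument applies to $t_e\inv gt_f\in F_u$ and the groups $D_{\bar e},D_{\bar f}$. It gives $e=f$ and $g\in t_eD_{\bar e}t_e\inv$.

Now assume that $h$ is hyperbolic. Its axis lies in $S_e\cap gS_f$, so $e=f$. We may arrange that the axis passes through $x_v=gx_v$, where $v=o(e)$, so that $g\in F_v$. The edges over $e$ at $x_v$ correspond to the cosets of $B_e$ in $F_v$. Those in $S_e$ are the cosets $dB_e$, and those in $gS_e$ are the cosets $gdB_e$, with $d\in D_e$. The axis supplies two cosets common to both lists. So in the Bass--Serre tree of $B_e*D_e$, the vertices $D_e$ and $gD_e$ have two common neighbors. They are therefore equal, and $g\in D_e$.
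\end{proof}

Let $\Omega_e\subset W_e\setminus1$ be the finite sets provided by Theorem~\ref{th:dehn}. Identify $W_e$ with $D_e*D_{\bar e}$ and choose $\psi_e$ by Lemma~\ref{lem:iso}. Put $\psi_{\bar e}=\psi_e\inv$, and for every oriented edge put
\[\Phi_e=\phi_e*\psi_e\colon F_{o(e)}\longrightarrow F_{o(\bar e)} .\]
Let $E$ be the fundamental group of the graph of groups with vertex groups $F_v$ and edge isomorphisms $\Phi_e$. Fix a main vertex $v_0$ and write $\free=F_{v_0}$. Then $E\cong\free\rtimes\pi_1(\Lambda,v_0)$.

\begin{proposition}\label{prop:hyp}
The group $E$ is hyperbolic, and $G$ embeds in $E$ as a quasiconvex subgroup. The monodromy $\pi_1(\Lambda,v_0)\to\Out(\free)$ is injective. Its image $\Gamma$ is purely atoroidal, and $E\cong E_\Gamma$.
\end{proposition}

\begin{proof}
Let $N_e$ be the kernel of $\psi_e*\mathrm{id}\colon W_e\to D_{\bar e}$. It is normally generated by the elements $d\inv t_e\psi_e(d)t_e\inv$ with $d\in D_e$. Hence $E=G^*/\langle\!\langle\bigcup_eN_e\rangle\!\rangle$. Each $N_e$ misses $\Omega_e$ and has free quotient, so Theorem~\ref{th:dehn} gives the first sentence.

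Suppose that a nontrivial element of $\pi_1(\Lambda,v_0)$ fixed the conjugacy class of some $a\in\free\setminus1$. A suitable lift to $E$ would commute with $a$, and the two would generate $\Z^2$. This is impossible in a hyperbolic group. The remaining assertions follow.
\end{proof}

\section{Acylindricity implies convex cocompactness}\label{sec:cc}

\begin{proposition}\label{prop:cc}
If the prepared splitting of $G$ satisfies $(A_\kappa)$ for some $\kappa\ge 2$, then the group $\Gamma$ of Proposition~\ref{prop:hyp} is convex cocompact.
\end{proposition}

Let $T$ be the universal cover of $\Lambda$, with a base vertex $\tilde v_0$ over $v_0$. The maps $\Phi_e$ transport a conjugacy class $\alpha$ of $\free$ from $\tilde v_0$ to every vertex of $T$. We keep the name $\alpha$ for the transported classes. For $\gamma\in\Gamma$, the class $\gamma\alpha$ looks at $\gamma\tilde v_0$ as $\alpha$ looks at $\tilde v_0$.

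Let $\eps$ be an oriented edge of $T$ lying over $e$. The \define{$\eps$--syllables} of $\alpha$ are the $e$--syllables of $\alpha$ at the origin of $\eps$. The map $\psi_e$ carries them bijectively to the $\bar\eps$--syllables. Write
\[s_\eps(\alpha)=\text{the number of short $\eps$--syllables of $\alpha$}.\]
Say that $\eps'$ \define{follows} $\eps$ if $\eps\eps'$ is a reduced path.

\begin{lemma}\label{lem:flow}
Let $\alpha$ be a nontrivial conjugacy class.
\begin{enumerate}
\item[(i)] If $\eps'$ follows $\eps$, then $s_{\eps'}(\alpha)\ge2s_\eps(\alpha)$.
\item[(ii)] Every reduced path of $\kappa$ edges contains an edge $\eps$ for which one of the following holds: $s_{\eps'}(\alpha)>0$ for every $\eps'$ following $\eps$, or $s_{\eps'}(\alpha)>0$ for every $\eps'$ following $\bar\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:iso}(ii), each short $\eps$--syllable gives a long $\bar\eps$--syllable. Lemma~\ref{lem:longshort}(b), applied at the terminal vertex of $\eps$, proves (i).

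Since $A_v$ is a retract of $F_v$, two elements of $A_v$ that are conjugate in $F_v$ are conjugate in $A_v$. So by $(A_\kappa)$, the path contains an edge $\eps$, lying over some $e$, such that $\alpha$ at the origin of $\eps$ does not meet $B_e$. Then $\alpha$ either meets $D_e$ or has an $\eps$--syllable. If it has a short $\eps$--syllable, (i) gives the first alternative. If it meets $D_e$ or has a long $\eps$--syllable, Lemma~\ref{lem:longshort} at the origin of $\eps$ gives the second.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cc}]
Fix a primitive element $x\in\free$. Let $M$ be the largest number of $e$--syllables of its conjugacy class, over the edges $e$ with origin $v_0$. Choose $j_0\ge1$ with $2^{2j_0-1}>M$.

Let $\gamma\in\Gamma$, and let $\eps_1\cdots\eps_{2\ell}$ be the geodesic in $T$ from $\tilde v_0$ to $\gamma\tilde v_0$. The number $\ell$ is comparable to the word length of $\gamma$. We will prove that
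\begin{equation}\label{eq:progress}
d_\fc\big(\langle x\rangle,\gamma\langle x\rangle\big)\ \ge\ \frac{\ell+1-2j_0}{\kappa}-1 .
\end{equation}
Orbit maps are Lipschitz, so this proves the proposition.

For $1\le j\le\ell$, the edges $\eps_{2j-1}$ and $\bar\eps_{2j}$ end at the same vertex, which lies over a midpoint. Say that a nontrivial class $\alpha$ is \define{left of $j$} if $s_{\eps_{2j-1}}(\alpha)>0$, and \define{right of $j$} if $s_{\bar\eps_{2j}}(\alpha)>0$. These notions have four properties.

\begin{enumerate}
\item[(1)] \emph{If $\alpha$ is left of $j<\ell$, then it is left of $j+1$.}

This is Lemma~\ref{lem:flow}(i).

\item[(2)] \emph{If $j+\kappa\le\ell$, then $\alpha$ is right of $j$ or left of $j+\kappa$.}

There are $2\kappa-2\ge\kappa$ edges strictly between $\eps_{2j}$ and $\eps_{2j+2\kappa-1}$. By Lemma~\ref{lem:flow}(ii), one of them, say $\eps_i$, has $s_{\eps_{i+1}}(\alpha)>0$ or $s_{\bar\eps_{i-1}}(\alpha)>0$. Lemma~\ref{lem:flow}(i) carries this positivity to $\eps_{2j+2\kappa-1}$ or to $\bar\eps_{2j}$.

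\item[(3)] \emph{If one proper free factor meets both $\alpha$ and $\beta$, and $\alpha$ is left of $j$, then $\beta$ is not right of $j$.}

Otherwise Lemma~\ref{lem:iso}(ii) shows that $\alpha$ has a full $\bar\eps_{2j-1}$--syllable and $\beta$ has a full $\eps_{2j}$--syllable. These are the two edges leaving a midpoint, so this contradicts Lemma~\ref{lem:mid}.

\item[(4)] \emph{If $j_0\le\ell$, then $x$ is not right of $j_0$, and $\gamma x$ is not left of $\ell+1-j_0$.}

If $x$ were right of $j_0$, Lemma~\ref{lem:flow}(i) would give $s_{\bar\eps_1}(x)\ge2^{2j_0-1}>M$. But $x$ has as many $\bar\eps_1$--syllables as $\eps_1$--syllables, and so has at most $M$. The same argument at $\gamma\tilde v_0$ applies to $\gamma x$.
\end{enumerate}

Let $\langle x\rangle=P_0,P_1,\dots,P_m=\gamma\langle x\rangle$ be an edge path in $\fc$. Choose a nontrivial conjugacy class $\alpha_i$ meeting $P_i$, with $\alpha_0$ the class of $x$ and $\alpha_m$ the class of $\gamma x$. Consecutive factors are nested up to conjugacy, so one proper free factor meets both $\alpha_i$ and $\alpha_{i+1}$.

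Suppose that $j_0+(m+1)\kappa\le\ell+1-j_0$. By (4) and (2), $\alpha_0$ is left of $j_0+\kappa$. For $i<m$, if $\alpha_i$ is left of $j_0+(i+1)\kappa$, then $\alpha_{i+1}$ is not right of that index, by (3). So by (2), $\alpha_{i+1}$ is left of $j_0+(i+2)\kappa$. By induction, $\alpha_m$ is left of $j_0+(m+1)\kappa$. By (1) it is left of $\ell+1-j_0$, which contradicts (4).

Hence $j_0+(m+1)\kappa>\ell+1-j_0$, and \eqref{eq:progress} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:embed}]
By Lemma~\ref{lem:prepare}, the given group is a free factor of infinite index in a hyperbolic group with a prepared splitting. In particular it is quasiconvex in that group. If the given splitting is acylindrical, the prepared one satisfies $(A_\kappa)$ for some $\kappa\ge2$. Now apply Propositions~\ref{prop:hyp} and~\ref{prop:cc}.
\end{proof}

\section{Applications}\label{sec:apps}

To deduce the classification theorems we need two standard constructions. The first splits a finitely presented free-by-free group, in the manner of Bieri and Strebel. The second makes a splitting clean, as in \cite{Wis02}.

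\begin{lemma}\label{lem:hnn}
Let $H$ be finitely presented, and let $N\lhd H$ be free with $H/N$ free of rank $k$. Then $H$ is an HNN extension, with $k$ stable letters, of a finitely generated subgroup $A_0\le N$ along finitely generated subgroups. Moreover, every finite-index subgroup of $A_0$ contains $A_0\cap H_1$ for some finite-index subgroup $H_1\le H$.
\end{lemma}

\begin{proof}
Choose $t_1,\dots,t_k\in H$ mapping to a basis of $H/N$. Take a finite presentation of $H$ whose generators are the $t_j$ and some elements $a_i\in N$. For some $\rho$, each relator is freely equal to a product of words $\gamma a_i^{\pm1}\gamma\inv$, where $\gamma$ is a reduced word of length at most $\rho$ in the $t_j$. Let $A_0\le N$ be generated by all $\gamma a_i\gamma\inv$ with $|\gamma|\le\rho$. The groups $A_0\cap t_j\inv A_0t_j$ are finitely generated by Howson's theorem. Let $H'$ be the HNN extension of $A_0$ along these groups, with edge maps given by conjugation by the $t_j$.

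Induction on $|\gamma|\le\rho$ shows that in $H'$ the word $\gamma a_i\gamma\inv$ equals the corresponding element of $A_0$. So the relators of $H$ hold in $H'$, and the resulting homomorphism $H\to H'$ is onto. Composing it with the natural map $H'\to H$ gives the identity. Therefore $H\cong H'$.

For the last assertion, choose a finitely generated free factor $A$ of $N$ containing $A_0$. By Kurosh's theorem, $A\cap t_j\inv At_j$ and $t_jAt_j\inv\cap A$ are free factors of $A$. Conjugation by $t_j$ is an isomorphism between them, so it extends to an automorphism $\Theta_j$ of $A$. The HNN presentation gives a homomorphism $H\to A\rtimes\Aut(A)$ that is the inclusion on $A_0$ and sends $t_j$ to $\Theta_j$.

Let $A_0'\le A_0$ have finite index. By Hall's theorem there is a characteristic finite-index subgroup $U\le A$ with $U\cap A_0\le A_0'$. Take $H_1$ to be the kernel of the induced map $H\to(A/U)\rtimes\Aut(A/U)$.
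\end{proof}

\begin{lemma}\label{lem:clean}
Let $H$ split as a finite graph of finitely generated free groups. Suppose that each finite-index subgroup of each vertex group $A_v$ contains the intersection of $A_v$ with a finite-index subgroup of $H$. Then the induced splitting of some finite-index subgroup of $H$ is clean.
\end{lemma}

\begin{proof}
By Hall's theorem, $B_e$ is a free factor of a finite-index subgroup $A_e\le A_{o(e)}$. Choose a normal finite-index subgroup $H_1\le H$ with $H_1\cap A_{o(e)}\le A_e$ for every $e$. By Kurosh's theorem, $H_1\cap B_e$ is a free factor of $H_1\cap A_{o(e)}$. Since $H_1$ is normal, every inclusion of an edge group in a vertex group of its splitting is conjugate in $H$ to one of these.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Assume (1), and let $H\le G$ be a free-by-free subgroup of finite index. By Lemmas~\ref{lem:hnn} and~\ref{lem:clean}, a finite-index subgroup of $H$ has a clean splitting. That subgroup is hyperbolic, so Theorem~\ref{th:embed} gives (3). Clearly (3) implies (2).

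Assume (2), and let $H\le G$ be a finite-index subgroup that embeds in $E_\Gamma$. Then $H\cap\free$ is free and $H/(H\cap\free)\le\Gamma$ is free. The hyperbolic group $E_\Gamma$ has cohomological dimension at most $2$. Gersten \cite{Ger} proved that finitely presented subgroups of such groups are hyperbolic. So $H$ is hyperbolic, and hence so is $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cc}]
Assume (1), and let $H\le G$ be a finite-index subgroup with the stated splitting. The vertex groups are quasiconvex because the edge groups are \cite[Proposition 1.2]{Bow98}. Wise's hierarchy theorem \cite[Theorem 13.3]{Wis21} says that a hyperbolic group with a quasiconvex hierarchy is virtually compact special. So $H$ is virtually compact special, and its quasiconvex subgroups are separable by \cite{HW}. In particular, the finite-index subgroups of the vertex groups are separable, and Lemma~\ref{lem:clean} applies. We obtain a finite-index subgroup $H_1$ with a clean splitting whose edge groups are quasiconvex.

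Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}. That is, for each edge group $B$ there is a bound on the number of distinct cosets $hB$ for which the subgroups $hBh\inv$ have infinite common intersection. The group $H_1$ is torsion-free, and its Bass--Serre tree has finitely many orbits of edges. So a nontrivial element fixes a bounded number of edges, and the splitting is acylindrical. Theorem~\ref{th:embed} gives (3).

Assume (3). The limit set of the infinite normal subgroup $\free$ is all of $\partial E_\Gamma$. A quasiconvex subgroup containing a finite-index subgroup of $\free$ would therefore have finite index. This gives (2).

Assume (2). Let $H\le G$ be the finite-index subgroup embedded in $E_\Gamma$, and put $N=H\cap\free$. The group $E_\Gamma$ is hyperbolic by \cite{DT1}, so $H$ is hyperbolic by Gersten's theorem. By Lemma~\ref{lem:hnn}, $H$ splits as a finite graph of finitely generated subgroups of $N$. These subgroups have infinite index in $\free$. When $\Gamma$ is purely atoroidal and convex cocompact, every finitely generated infinite-index subgroup of $\free$ is undistorted in $E_\Gamma$ \cite{DT2,MR}. So the edge groups are undistorted in $H$, and hence quasiconvex. This gives (1).
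\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:VH}]
In a $\mathcal{VH}$ complex the edges are labeled vertical or horizontal, and the labels alternate around each square. Subdivide so that the hyperplanes are two-sided, and cut along those dual to horizontal edges. This expresses the complex as a finite graph of finite graphs. Nonpositive curvature makes the attaching maps locally injective. The edge groups are hyperplane stabilizers, so they are quasiconvex. Thus Theorem~\ref{th:cc} applies.

A graph product of finite groups over a finite bipartite graph without $4$--cycles is hyperbolic and virtually torsion-free. It acts properly and cocompactly on a CAT(0) square complex, the Davis realization of its right-angled building. The bipartition gives this complex an invariant $\mathcal{VH}$ structure. So the first assertion applies to a torsion-free subgroup of finite index.
\end{proof}

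\end{document}
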